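\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{hyp}[theor]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Sc}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Macrodispersion for log-normal coefficients]{Macrodispersion for log-normal coefficients\\ in dimension three and higher}
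\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a tracer carried, without molecular diffusion, by the Darcy flow of a log-normal medium in dimension $d\ge3$. For covariances of Mat\'ern type with smoothness $\nu>1$ and arbitrary variance, we prove that the tracer converges to a non-degenerate Brownian motion and that the transport equation homogenizes to an advection-diffusion equation. In particular, transverse macrodispersion does not vanish. The proof extracts a hidden Markov chain from the deterministic motion, by means of local changes of the medium that deflect streamlines and are invisible from outside.

\medskip\noindent
MSC: 35R60, 35B27, 60F17, 60K37, 76S05

\noindent
Keywords: stochastic homogenization, log-normal coefficients, Darcy flow, macrodispersion, invariance principle
\end{abstract}

\maketitle
\tableofcontents

\section{Main results}

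\subsection{Transport in log-normal media}

Log-normal fields are the standard model for the permeability of an aquifer. Clozeau, Gloria and Qi \cite{CGQ} developed a quantitative homogenization theory for the corresponding pressure equation, which describes the oscillations and fluctuations of the Darcy velocity. In hydrology this velocity is an intermediate object: one wants to know how it spreads a solute. The theory of Gelhar and Axness \cite{GA} and Dagan \cite{Da} predicts that heterogeneity alone causes diffusive spreading, called macrodispersion.

That theory is a first-order expansion in the variance, and it leaves two questions open. The first is whether pure advection is really diffusive at a fixed, possibly large, variance. The second is whether the solute spreads across the mean flow. Transverse dispersion vanishes at first order. In dimension three, formal higher-order expansions \cite{ADK}, an inclusion model \cite{JSBD} and simulations \cite{BD} give a positive value. Lester and coauthors \cite{Le1,Le2} argue instead that it is zero for smooth scalar permeabilities, because such flows have no helicity. They attribute the positive values to non-smooth coefficients or to numerical errors.

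The classical limit theorems for tracers rely on weak coupling \cite{KP}, on molecular diffusion \cite{Oe,KT}, or on decorrelation in time (see \cite{KLO}). None of these is available here. Moreover, the Darcy velocity may stagnate, and it depends on remote coefficients through a kernel of size $|x|^{-d}$ whose effect the trajectories may amplify exponentially. We answer both questions positively for the following fields.

\begin{hyp}\label{hyp}
Let $d\ge3$ and $a=\exp(G)$, where $G$ is a centered stationary Gaussian field on $\R^d$. Its spectral density is smooth and satisfies, for some $\nu>1$ and all multi-indices $\alpha$,
\[
\hat{\mathcal C}(k)\gtrsim(1+|k|)^{-d-2\nu},\qquad |\partial^\alpha\hat{\mathcal C}(k)|\lesssim_\alpha(1+|k|)^{-d-2\nu}.
\]
\end{hyp}

This is assumed throughout. It covers all Mat\'ern fields with $C^1$ sample paths, with any variance and any anisotropic correlation lengths. It does not cover the exponential covariance ($\nu=\frac12$), for which the velocity is not Lipschitz, or the Gaussian covariance.

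Write $B(x)=B_1(x)$, $B=B(0)$, and let $\Hc(U)$ be the space of $w\in H^1(U)$ with $\nabla\cdot a\nabla w=0$. We use the following consequences of \cite[Theorems 1.8 and 1.9, Propositions 1.10 and 3.3]{CGQ} and of local Schauder estimates.
\begin{enumerate}
\item[(H1)] There are centered stationary fields $\phi_i$ and $\sigma_i$, with $\sigma_i$ skew-symmetric, and a positive definite matrix $\bar a$ such that $a(e_i+\nabla\phi_i)=\bar ae_i+\nabla\cdot\sigma_i$. The norms $\|\phi_i\|_{C^2(B)}$ and $\|\sigma_i\|_{L^\infty(B)}$ have all moments.
\item[(H2)] There is a radius $r_\star$ with all moments such that $\fint_{B_r}a|\nabla w|^2\lesssim\fint_{B_R}a|\nabla w|^2$ for $w\in\Hc(B_R)$ and $r_\star\le r\le R$.
\end{enumerate}

\subsection{Macrodispersion}

Hypothesis~\ref{hyp} is invariant under rotations, so we may take the mean pressure gradient to be $e_1$. Set
\[
u:=x_1+\phi_1,\qquad v:=a\nabla u,\qquad \bar v:=\bar ae_1,\qquad J:=\sqrt a\,\nabla u .
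\]
The velocity $v$ is $C^1$, divergence-free and of sublinear growth. Let $X_t$ be its flow.

\begin{theor}[Invariance principle]\label{th:clt}
There is a deterministic positive definite matrix $D$ such that, as $\e\downarrow0$, the process $t\mapsto\e\big(X_{t/\e^2}(0)-\bar vt/\e^2\big)$ converges in law in $C(\R_+;\R^d)$ to a Brownian motion with covariance $2Dt$.
\end{theor}

The only randomness here is that of the medium. For a plume, no ensemble average is needed.

\begin{theor}[Homogenization of the transport equation]\label{th:plume}
Let $c_0\in L^2(\R^d)$, and let $c_\e$ and $\bar c$ solve
\[
\partial_tc_\e+\tfrac1\e v(\tfrac x\e)\cdot\nabla c_\e=0,\qquad \partial_t\bar c=\nabla\cdot D\nabla\bar c,\qquad c_\e(0)=\bar c(0)=c_0 .
\]
For all $t\ge0$ and $\varphi\in L^2(\R^d)$, we have $\int c_\e(t,x+\bar vt/\e)\varphi(x)\,dx\to\int\bar c(t)\varphi$ in probability.
\end{theor}

Since $\|c_\e(t)\|_{L^2}$ is conserved, the convergence cannot be strong.

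\subsection{Small velocities}

Longitudinal dispersion would be anomalous if slow regions were too frequent. The next result excludes this at every variance.

\begin{theor}[Small velocities]\label{th:small}
Let $m\ge1$, $L\ge1$ and $\alpha<d$. For all $z_1,\dots,z_m\in B_L$ at mutual distance at least $1$ and all $0<\delta<1$,
\[
\Pm\big(\max\nolimits_k|J(z_k)|\le\delta\big)\lesssim_{m,L,\alpha}\delta^{m\alpha}.
\]
In particular, $\E[|J(0)|^{-\alpha}]<\infty$ for $0<\alpha<d$.
\end{theor}

\subsection{General strategy}

In Section~\ref{sec:inv} we construct perturbations of $G$ in a small ball that leave $u$ unchanged outside the ball and displace the exiting tracer in any direction. Such perturbations have no far field for the flow to amplify. Section~\ref{sec:small} proves Theorem~\ref{th:small}. In Section~\ref{sec:hidden} we show that the invisible degrees of freedom of different cells are conditionally independent, once a sparse determinantal set of cells is frozen. As $u$ increases along trajectories, the crossings of the levels $\{u=n\}$ then form a Markov chain in a random environment. Section~\ref{sec:poinc} proves a Poincar\'e inequality for this chain, from which Section~\ref{sec:limit} deduces the limit theorems.

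Several ingredients have precedents. Perturbations invisible to finitely many measurements appear in \cite{CHS}; here a whole exterior field must be preserved. The frozen set plays the role of the spanning tree in Kirchhoff's theorem, see \cite{BP,Ly}. Doubling inequalities are propagated by compactness as in \cite{LS}. The resolvent method and the forward-backward martingale decomposition are classical \cite{KV,KLO}, and the use of sublinearity to exclude harmonic cocycles follows \cite{KT}.

\section{Invisible perturbations}\label{sec:inv}

\subsection{Roughness of the coefficient field}

Fix a non-integer $s\in(1,\nu)$ with $\nu-s<\frac14$, and set $k_0=\lceil\nu\rceil+2$. The Cameron--Martin norm $\|h\|_*$ of $G$ is equivalent to the $H^{\nu+d/2}$ norm, so that
\begin{equation}\label{CM}
\sum_{z\in\Z^d}\|h\|_{C^s(B_d(z))}^2\lesssim\|h\|_*^2 .
\end{equation}
Let $\psi=\Delta^{k_0+d}\psi_0$, with $\psi_0\in C_c^\infty(B)$ radial and non-zero. For dyadic $\lambda\ge1$ let $P_\lambda$ be the convolution with $\lambda^d\psi(\lambda\cdot)$, and set
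\begin{gather*}
H_\lambda:=\lambda^{\nu-2}P_\lambda\nabla^2G,\qquad \mathsf T_\lambda:=\E[H_\lambda\otimes H_\lambda],\\
\Nc(x):=1+\|G\|_{C^s(B_2(x))}+\sup_\lambda\lambda^{1/2}\|H_\lambda\otimes H_\lambda-\mathsf T_\lambda\|_{H^{-1}(B(x))}.
\end{gather*}
With $\mathsf T_\lambda$ fixed, $\Nc$ makes sense for any real or complex function $G$. The following lemma is proved in the appendix.

\begin{lem}\label{lem:N}
On symmetric matrices, $\mathsf T_\lambda$ and $\mathsf T_\lambda^{-1}$ are bounded uniformly in $\lambda$. We have $\Pm(\sup_B\Nc>r)\lesssim e^{-cr}$. Replacing $G$ by $G+g$ changes $\Nc(x)$ by at most $C(\Nc(x)+\|g\|)\|g\|$, where $\|g\|=\|g\|_{C^{k_0}(B_2(x))}$.
\end{lem}

The rest of this section is deterministic, and $u$ denotes any local solution. We first show that a scalar perturbation which resonates with the oscillations of $G$ acts like a matrix-valued one. For $u,w\in\Hc(U)$ set
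\begin{equation}\label{stress}
S:=a\big((\nabla u\cdot\nabla w)\mathrm{Id}-\nabla u\otimes\nabla w-\nabla w\otimes\nabla u\big),\quad\text{so that}\quad S\nabla u=-(\nabla u\cdot\nabla u)\,a\nabla w .
\end{equation}

\begin{lem}\label{lem:pol}
Let $U=B_\rho(x_0)$ with $\rho\le1/\Nc(x_0)$. Let $\varphi$ be a $C^1$ field of symmetric matrices supported in $B_{\rho-r}(x_0)$, and let $\lambda\ge4/r$. The function
\[
h_\lambda[\varphi]:=\lambda^{\nu-2}\Delta P_\lambda(\mathsf T_\lambda^{-1}\varphi:H_\lambda)
\]
satisfies $\|h_\lambda[\varphi]\|_{C^k}\lesssim_k\lambda^{k+\nu+2}\|\varphi\|_\infty$, and for all $u,w\in\Hc(U)$,
\[
\Big|\int h_\lambda[\varphi]\,a\nabla u\cdot\nabla w-\int\varphi:S\Big|\lesssim r^{-C}\lambda^{-1/2}\|\varphi\|_{C^1}\|\sqrt a\nabla u\|_{L^2(U)}\|\sqrt a\nabla w\|_{L^2(U)} .
\]
This also holds for complex $G$.
\end{lem}

\begin{proof}
We have $\Nc(x_0)\le1/r$ and $|H_\lambda|\lesssim\lambda^{\nu-s}/r$, which gives the first bound. Divide $a$ by $a(x_0)$ and normalize the two energies to $1$. Below, $O(\cdot)$ hides powers of $1/r$. Schauder estimates for $\Delta u=-\nabla G\cdot\nabla u$ give $\nabla u,\nabla w=O(1)$ in $C^s(B_{\rho-r/2}(x_0))$. With $Z=\nabla u\cdot\nabla w$, Bochner's identity reads
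\[
\Delta(aZ)=S:\nabla^2G+a\big(2\nabla^2u:\nabla^2w+\nabla G\cdot\nabla Z+|\nabla G|^2Z\big).
\]
The last term is $O(1)$ in $C^{s-1}$, so its image under $P_\lambda$ is $O(\lambda^{1-s})$. Also
\[
P_\lambda\big((S-S(x)):\nabla^2G\big)(x)=O(\lambda^{1-s}).
\]
Indeed, the Taylor polynomial of $G$ at $x$ contributes $O(\lambda^{-s})$ because $S\in C^s$, and the remainder contributes $O(\lambda^{1-s})$ after one integration by parts. Hence
\[
\lambda^{\nu-2}P_\lambda\Delta(aZ)=S:H_\lambda+O(\lambda^{\nu-s-1}).
\]
Multiply by $\mathsf T_\lambda^{-1}\varphi:H_\lambda$, integrate, and replace $H_\lambda\otimes H_\lambda$ by $\mathsf T_\lambda$. The total error is $O(\lambda^{2(\nu-s)-1}+\lambda^{-1/2})\|\varphi\|_{C^1}$.
\end{proof}

\begin{cor}\label{cor:orth}
Let $\rho\le1/\Nc(y)$, and let $u,w\in\Hc(B_\rho(y))$ satisfy $|\nabla u|\le A|\nabla u(y)|$ and $|\nabla w|\le A|\nabla w(y)|$. Then
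\[
\sup_{B_{\rho/2}(y)}|\nabla u\cdot\nabla w|\gtrsim_A\rho^C|\nabla u(y)||\nabla w(y)| .
\]
In particular, if $\nabla u\ne0$ and $\nabla u\cdot\nabla w=0$ on an open set, then $\nabla w=0$ there.
\end{cor}

\begin{proof}
Normalize $a(y)=|\nabla u(y)|=|\nabla w(y)|=1$. Then $|S(y)|\ge1$ by \eqref{stress}, and $|\nabla S|\lesssim_A1/\rho$ on $B_{\rho/2}(y)$. Let $\varphi$ be $S(y)$ times a bump of radius $c\rho$, so that $\int\varphi:S\gtrsim\rho^d$. Apply Lemma~\ref{lem:pol} with $\lambda$ a large multiple of a large power of $1/\rho$.
\end{proof}

\subsection{Deflecting a streamline}

\begin{prop}\label{prop:inv}
Let $Q$ be a ball on which $\Nc$ is bounded. Let $u\in\Hc(Q)$ have trace $b_0$, and let $x_0\in Q$ satisfy $\nabla u(x_0)\ne0$. For $\rho$ small, set $t_0=5\rho/|v(x_0)|$ and $x^\pm=X_{\pm t_0}(x_0)$. There are smooth functions $V_1(g,b),\dots,V_d(g,b)$ supported in $\bar B_{2\rho}(x_0)$, defined for $(g,b)$ near $(0,b_0)$ in $C^{k_0}\times H^{1/2}(\partial Q)$ and analytic with values in every $C^k$, such that:
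\begin{enumerate}
\item[(i)] for the field $G+g$ and the Dirichlet datum $b$, the derivative of the solution in the direction $V_i(g,b)$ vanishes outside $\bar B_{2\rho}(x_0)$;
\item[(ii)] the derivatives of $X_{2t_0}(x^-)$ in the directions $V_i(0,b_0)$ span $\R^d$.
\end{enumerate}
The construction applies, with uniform bounds, to all fields $C^1$-close to $G$ that obey the same bound on $\Nc$, and it depends continuously on the field.
\end{prop}

\begin{proof}
Take $x_0=0$.

\step1 An exact right inverse.

We construct a linear map $\mathcal R$, bounded from $L^2(B_\rho)^d$ to every $C^k$ and with values supported in $\bar B_{2\rho}$, such that
\begin{equation}\label{rinv}
\int(\mathcal Rf)\,a\nabla u\cdot\nabla w=\int af\cdot\nabla w\qquad\text{for all }w\in\Hc(B_{2\rho}).
\end{equation}
Let $U_n=B_{(2-2^{-n})\rho}$ and $r_n=2^{-n-3}\rho$. Let $\Pi_n$ be the projection of $L^2(U_n)^d$ onto $\nabla\Hc(U_n)$ that is orthogonal for the bilinear form $\int af\cdot f'$. Start from $f_0=f$. Given $f_n\in L^2(U_n)^d$, extended by zero, let $\tilde f_n$ be its mollification at scale $r_n^{C_1}$. With $\lambda_n\simeq r_n^{-C_2}$, set
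\[
h_n:=h_{\lambda_n}\Big[-\frac{\operatorname{sym}(\tilde f_n\otimes\nabla u)}{\nabla u\cdot\nabla u}\Big],\qquad f_{n+1}:=\Pi_{n+1}(f_n-h_n\nabla u).
\]
By \eqref{stress}, Lemma~\ref{lem:pol} and interior regularity, we have for $w\in\Hc(U_{n+1})$
\[
\Big|\int a(f_n-h_n\nabla u)\cdot\nabla w\Big|\lesssim r_n^{-C}\big(r_n^{C_1}+r_n^{-CC_1}\lambda_n^{-1/2}\big)\|f_n\|_{L^2}\|\nabla w\|_{L^2}.
\]
Choosing $C_1$ and then $C_2$ large gives $\|f_{n+1}\|_{L^2}\lesssim2^{-n}\|f_n\|_{L^2}$. Thus $f_n$ decays faster than any exponential, while $\|h_n\|_{C^k}\lesssim_k2^{C_kn}\|f_n\|_{L^2}$. The sum $\mathcal Rf:=\sum_nh_n$ converges and satisfies \eqref{rinv}.

These estimates are uniform for $(g,b)$ in a small complex neighborhood of $(0,b_0)$, and for the nearby fields in the statement. Each term is holomorphic in $(g,b)$ and continuous in the field, hence so is the sum.

For $h\in C_c^\infty(B_\rho)$ set $V[h]:=h-\mathcal R\Pi_0(h\nabla u)$. Then $V[h]a\nabla u$ is orthogonal to $\nabla\Hc(B_{2\rho})$. Let $\dot u\in H^1_0(B_{2\rho})$ solve $\nabla\cdot a(\nabla\dot u+V[h]\nabla u)=0$. Since $H^1=H^1_0\oplus\Hc$ on $B_{2\rho}$, the extension of $\dot u$ by zero solves the same equation in $Q$. So $V[h]$ satisfies (i).

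\step2 Proof of (ii).

Let $\gamma(t)=X_t(x^-)$ for $0\le t\le2t_0$, a nearly straight $C^2$ arc. For $p\in\R^d$ set $p(t)=\nabla X_{2t_0-t}(\gamma(t))^Tp$. The derivative of $p\cdot X_{2t_0}(x^-)$ in a direction $h$ is
\[
\ell(h)=\int p(t)\cdot(hv+a\nabla\dot u)(\gamma(t))\,dt=\int p(t)\cdot(hv)(\gamma(t))\,dt+\int w_1\,v\cdot\nabla h .
\]
Here $w_1(y)=\int a(\gamma(t))\,p(t)\cdot\nabla_x\Gamma_Q(\gamma(t),y)\,dt$, with $\Gamma_Q$ the Dirichlet Green function. The function $w_1$ is integrable, and it is $a$-harmonic off $\gamma$.

Suppose that $\ell(V[h])=0$ for all $h\in C_c^\infty(B_\rho)$. We must show that $p=0$. Since $\ell\circ\mathcal R$ is bounded on $L^2$, there is $w_0\in\Hc(B_\rho)$ with $\ell(h)=\int h\,v\cdot\nabla w_0$. With $w=w_0+w_1$, this reads
\begin{equation}\label{dual}
\int p(t)\cdot(hv)(\gamma(t))\,dt+\int w\,v\cdot\nabla h=0 .
\end{equation}
Hence $\nabla u\cdot\nabla w=0$ on $B_\rho\setminus\gamma$, which is connected because $d\ge3$. By Corollary~\ref{cor:orth}, $w$ is constant. Then \eqref{dual} gives $p(t)\cdot v=0$ on $\gamma\cap B_\rho$. Moreover $w_1$ is now $a$-harmonic in all of $B_\rho$, which means that $\int p(t)\cdot(a\nabla\zeta)(\gamma(t))\,dt=0$ for all $\zeta\in C_c^2(B_\rho)$. Taking $\zeta$ that vanishes on $\gamma$ shows that $p(t)$ is parallel to $v$. Thus $p=0$.
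\end{proof}

\section{Control of small velocities}\label{sec:small}

We first find a point where $J$ is not small, and then propagate this information along a chain of small balls.

\subsection{Large-scale doubling}

Let $U_r=\{x\cdot\bar a^{-1}x<r^2\}$ and $e_w(r)=\fint_{U_r}a|\nabla w|^2$.

\begin{lem}\label{lem:doub}
For $r$ large, the following holds with probability at least $1-\exp(-r\log^{3/2}r)$. Every $w\in\Hc(U_r)$ with $e_w(\frac r2)\ge\frac12e_w(r)$ satisfies $e_w(\frac r4)\ge\frac12e_w(\frac r2)$.
\end{lem}

\begin{proof}
By (H1) and the maximal ergodic theorem, there is a set $\Omega_0$ of probability at least $\frac12$ on which, for all $r\ge2$ and $p\ge1$,
\[
\fint_{B_r}(a+a^{-1}+|\phi|+|\nabla\phi|+|\sigma|)^p\le C_p,\qquad\sup_{B_r}|G|\le C\log^{1/2}r .
\]
By Borell's inequality \cite{Bo}, it suffices to treat $a=a_0e^h$, with $\log a_0\in\Omega_0$ and $\|h\|_*^2\le2r\log^{3/2}r$. Suppose that the claim fails along a sequence $r\uparrow\infty$, and normalize $e_w(r)=1$. Below, $\phi$ and $\sigma$ are the correctors of $a_0$, and $q<2$ is close to $2$.

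\step1 Compactness.

Call a unit cube bad if $|h|>\log^{7/8}r$ somewhere on it. By \eqref{CM} there are $O(r\log^{-1/4}r)$ bad cubes. Off them, $a^{\pm1}\le r^{o(1)}$ in $U_r$. Since $\int h^2\le r^{1+o(1)}$, we also have $e^{\pm h}\to1$ there in every averaged $L^p$ norm.

By the pigeonhole principle, some shell $U_{r'+C}\setminus U_{r'}$ in $U_r$, with $r'=(1-o(1))r$, meets no bad cube and carries energy at most $r^{d-1+o(1)}$. The resistance between two unit balls of such a shell is $O(\log r)$ for the Laplacian, because $d-1\ge2$. Local boundedness and the maximum principle therefore give $|w|\le r^{(d-1)/2+o(1)}$ in $U_{r'}$, after subtracting a constant.

Let $\chi$ be the distance to the bad cubes, truncated at $1$. Then
\[
\fint_{U_{r'}}|w\nabla\chi|^q\le r^{1-d+q(d-1)/2+o(1)}\to0 .
\]
Rescale $U_r$ to $U_1$, preserving gradients. Along a subsequence, $\chi w$ converges up to constants to some $\bar w$, weakly in $W^{1,q}_{\rm loc}$ and strongly in $L^{q'}_{\rm loc}$. Also $\chi a\nabla w\rightharpoonup\bar j$ in $L^q$.

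\step2 Identification of the limit.

Let $\pi(x)=(\pi_1(x_1),\dots,\pi_d(x_d))$, where $\pi_k(0)=0$, and $\pi_k'$ equals $0$ on the $k$-th projection of $\{\chi<1\}$ and $1$ elsewhere. These projections have length $o(1)$. For $\varphi\in C_c^\infty(U_1)$, the function $\tilde\varphi=\varphi\circ\pi$ thus tends to $\varphi$ uniformly and in every $W^{1,p}$, and $\nabla\tilde\varphi=0$ on $\{\chi<1\}$.

Testing the equation with $\tilde\varphi$ gives $\nabla\cdot\bar j=0$. Testing it with $\tilde\varphi\chi r^{-1}\phi_i(r\cdot)$ gives $\chi a\nabla w\cdot(e_i+\nabla\phi_i)\rightharpoonup\bar j_i$. Up to $o(1)$ in $L^1_{\rm loc}$, this product equals $\nabla(\chi w)\cdot(\bar ae_i+\nabla\cdot\sigma_i)$. The latter tends to $\nabla\bar w\cdot\bar ae_i$ in distributions, by skew-symmetry of $\sigma_i$. So $\bar j=\bar a\nabla\bar w$. Finally, testing with $\tilde\varphi(w-c)$, with the constants $c$ of Step~1, gives
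\[
\int\varphi\,a|\nabla w|^2\to-\int\bar w\,\bar j\cdot\nabla\varphi=\int\varphi\,\nabla\bar w\cdot\bar a\nabla\bar w .
\]

The mean energy of the $\bar a$-harmonic function $\bar w$ on $U_\rho$ has the form $\bar e(\rho)=\sum_kc_k\rho^{2k}$, with $c_k\ge0$. We have obtained $\bar e(1)\le1\le2\bar e(\frac12)$ and $\bar e(\frac14)\le\frac12\bar e(\frac12)$. This forces equality in the Cauchy--Schwarz inequality $\bar e(\frac12)^2\le\bar e(1)\bar e(\frac14)$. Hence a single $c_k$ is non-zero and $4^{-k}=\frac12$, which is impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{th:small}}

Write $\delta=e^{-t}$ with $t$ large, fix a small $\kappa>0$, and set $R=t\log^{-5/4}t$. Call an event \emph{likely} if its complement has probability $O(e^{-Kt})$ for every $K$.

\step1 The response kernel.

Let $\Pi$ be the orthogonal projection of $L^2(\R^d)^d$ onto the closure of $\sqrt a\nabla C_c^\infty$, and let $\Pi(x,y)$ be its kernel off the diagonal.

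By (H2) and Caccioppoli's inequality, $u$ is the only $a$-harmonic function for which $\fint_{B_r}|u-x_1|^2$ stays bounded and $\fint_{B_r}(u-x_1)\to0$ as $r\uparrow\infty$. Since $G(x)=o(\log|x|)$, Hardy's inequality gives $\fint_{B_r}w^2\to0$ for every $w$ in the completion $\dot H_a$ of $C_c^\infty$ for the norm $\|\sqrt a\nabla w\|_{L^2}$. Therefore
\begin{equation}\label{local}
\text{a compactly supported change of $G$ changes $u$ by an element of $\dot H_a$.}
\end{equation}
In particular, the derivative of $J$ in a direction $h$ is $\frac12hJ-\Pi(hJ)$.

We need two bounds. First, let $B_r(x)$ and $B_{r'}(y)$ be disjoint, with $|\nabla G|$ at most $1/r$ and $1/r'$ on them respectively. Then $\|\Pi\|\le1$ and interior estimates give
\begin{equation}\label{off}
|\Pi(y,x)|\lesssim(rr')^{-d/2}.
\end{equation}
Second, let $M(x)=1+\|G\|_{C^s(B(x))}$. If $M(x)|x-y|$ is small enough, then
\begin{equation}\label{diag}
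|\Pi(y,x)p|\simeq|x-y|^{-d}|p|\qquad\text{for all }p\in\R^d .
\end{equation}
To see this, rescale to $x=0$, $|y|=1$ and $a(0)=1$, and let $M(x)|x-y|\to0$. Then $a\to1$ in $C^s_{\rm loc}$. For $f\in C_c^\infty$, any weak limit of $\Pi f$ is a gradient in $L^2$ with the same divergence as $f$. By interior estimates the kernel thus converges to that of the Helmholtz projection, which at $|y|=1$ is a non-zero multiple of the invertible matrix $\mathrm{Id}-d\,y\otimes y$.

\step2 Construction of chains.

By (H1) and an integration by parts, it is likely that $e_u(r)$ and $e_u(r/2)$ are within ten percent of $\bar v_1$ at $r=e^{\kappa t}$. Since $R\log^{3/2}R\gg t$, we can iterate Lemma~\ref{lem:doub} down to scale $R$. Hence any given ball of radius $CR$ likely contains a point where $|J|\ge2e^{-\kappa t}$. As $|\nabla J|\le e^{\kappa t}$ is likely there, the ball also contains a point of the grid $e^{-3\kappa t}\Z^d$ where $|J|\ge e^{-\kappa t}$.

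Choose thin convex cones with vertices $z_k$, at mutual distance at least $c_0(m,L)\in(0,1)$. For their axes one can take the rays pointing away from a point that lies off all lines $z_kz_l$. In the $k$-th cone choose a ball as above, at distance $O(R)$ from $z_k$, and call its grid point $y_k$.

For fixed $y$, the variable $\int_{B_{CR}}(1+\|G\|_{C^s(B_3(x))})|x-y|^{1-d}dx$ has mean $O(R)$. By \eqref{CM} and $2(d-1)>d$, it is $O(1)$-Lipschitz for $\|\cdot\|_*$. By Gaussian concentration it is likely $O(R)$, simultaneously for all $z_k$ and all grid points $y\in B_{CR}$. Averaging over a point $o$ of the $k$-th ball, we find a broken line $[z_k,o]\cup[o,y_k]$ along which the integral of $1+\|G\|_{C^s(B_3(\cdot))}$ is $O(R)$.

Fix $\delta_0\ll c_0$. Cut these lines into steps of length comparable to $\delta_0/(1+\|G\|_{C^s(B_2(\cdot))})$, and round the intermediate points to $t^{-4}\Z^d$. We obtain chains $z_k=x_0^k,\dots,x_{n_k}^k=y_k$, at mutual distance at least $c_0/2$, with steps longer than $t^{-3}$ and with $\sum_kn_k\le N:=CR$. There are at most $t^{CR}e^{3dm\kappa t}=e^{(3dm\kappa+o(1))t}$ possible systems of chains.

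Let $\mathbb B$ be a ball of radius $O(R)$ that contains their unit neighborhoods. Let $\mathcal B$ be the family of functions $2^{-j}h_0(t^{C_0}(\cdot-y))$, with $0\le j\le4t$ and $y\in\mathbb B\cap t^{-C_0}\Z^d$. Here $h_0\ge0$ is a fixed bump and $C_0$ is large. It is likely that, for some system of chains, the following holds with $\gamma=1$:
\begin{equation}\label{good}
\begin{gathered}
M(x_i^k)|x_{i+1}^k-x_i^k|\le\gamma\delta_0,\qquad|J(y_k)|\ge e^{-\kappa t}/\gamma,\\
\sup_{\mathbb B}\Nc\le\gamma t^2,\qquad\sup_{\mathbb B}|J|\le\gamma e^t,\qquad|\langle h,G\rangle_*|\le\gamma t\|h\|_*\quad(h\in\mathcal B).
\end{gathered}
\end{equation}
We now fix a system, and let $\mathcal G_n$ be the event \eqref{good} with $\gamma=1+n/N$.

\step3 One step along the chains.

Fix indices $i_k<n_k$. Write $n=\sum_ki_k$, $x^k=x^k_{i_k}$, $\hat x^k=x^k_{i_k+1}$ and $r_k=|x^k-\hat x^k|$. Let $e^{-t}\le\Gamma\le A\le e^{-\kappa t}$, and let $\mathcal E\subset\mathcal G_n$ be an event on which $|J(x^k)|\le\Gamma$ and $|J(\hat x^k)|\ge A$ for all $k$. Let $\mathcal E'$ be an event containing every field in $\mathcal G_{n+1}$ whose $J$ differs by at most $A$ on $\mathbb B$ from that of some field in $\mathcal E$. We claim that
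\begin{equation}\label{onestep}
\Pm(\mathcal E)\le t^C(\Gamma/A)^{md}\,\Pm(\mathcal E').
\end{equation}

Take $G\in\mathcal E$ and $\rho=t^{-5}$. Starting from $\hat x^k$, move by at most $\rho$ whenever this doubles $|J|$. After $O(t)$ moves we reach a point $\tilde x^k$ with $|J(\tilde x^k)|\ge A$ and $|J|\le2|J(\tilde x^k)|$ on $B_\rho(\tilde x^k)$.

Given a unit vector $p=(p_l)\in\R^{md}$, let $W=\sum_l\Pi(\cdot,x^l)p_l$, and choose $k$ maximizing $r_k^{-d/2}|p_k|$. For $l\ne k$, \eqref{off} gives $|\Pi(\cdot,x^l)|\lesssim(\delta_0/c_0)^d(r_kr_l)^{-d/2}$ on $B_\rho(\tilde x^k)$. With \eqref{diag}, this yields $|W|\simeq r_k^{-d}|p_k|\ge t^{-C}$ on that ball. There $W=\sqrt a\nabla w$ with $w$ $a$-harmonic. By Corollary~\ref{cor:orth} and interior estimates, there is $h\in\mathcal B$, supported in $B_{3\rho/4}(\tilde x^k)$ and of amplitude comparable to $A/|J(\tilde x^k)|$, such that
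\[
\Big|\int hJ\cdot W\Big|\ge t^{-C}A,\qquad\|hJ\|_{C^1}\le t^CA .
\]
Up to sign, the integral is the derivative of $\sum_lp_l\cdot J(x^l)$ in the direction $h$. Choosing $p$ successively orthogonal to the derivatives already obtained, we find $h_1,\dots,h_{md}\in\mathcal B$ with the following property. If $J_\beta$ corresponds to $G+\beta\cdot h$, the map $\beta\mapsto(J_\beta(x^k))_k$ has Jacobian at least $t^{-C}A^{md}$ at $0$.

The energy estimate and Schauder estimates at scale $t^{-C}$ give $\sup_{\mathbb B}|J_\beta-J|\le t^C|\beta|A$ for complex $|\beta|\le t^{-C}$. Let $\epsilon$ be a large power of $1/t$. By Cauchy's estimates, the above map is injective on $\{|\beta|\le2\epsilon\}$, with the same Jacobian bound. So the set of such $\beta$ with $G+\beta\cdot h\in\mathcal E$ has volume at most $t^C(\Gamma/A)^{md}$. For all these $\beta$ we have $G+\beta\cdot h\in\mathcal E'$, by Lemma~\ref{lem:N}. By the last condition in \eqref{good}, the Gaussian density varies by a bounded factor on this ball.

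Split $\mathcal E$ according to the $t^C$ choices of $(h_j)$, and disintegrate $\Pm$ along the span of the $h_j$. In each fiber, take a maximal $2\epsilon$-separated subset of the corresponding part of $\mathcal E$. The balls of radius $2\epsilon$ around its points cover that part, and those of radius $\epsilon$ are disjoint and lie in $\mathcal E'$. This proves \eqref{onestep}.

\step4 Iteration.

For $i=(i_k)$ set
\[
\Phi(i):=\sup_{\Gamma\ge e^{-t}}\Gamma^{-md}\,\Pm\big(\mathcal G_{|i|},\ \max\nolimits_k|J(x^k_{i_k})|\le\Gamma\big).
\]
If some $i_k=n_k$, then $\Phi(i)\le(2e^{\kappa t})^{md}$. Otherwise, consider the event in this definition with $\Gamma\le e^{-\kappa t}$. The part where some $|J(\hat x^k)|\le\Gamma$ is controlled by $\Phi(i+e_k)$. On the rest, let $A$ be the largest number $2^j\Gamma$ not exceeding $e^{-\kappa t}$ or any $|J(\hat x^k)|$; it takes $O(t)$ values. If $2A>e^{-\kappa t}$, use \eqref{onestep} with $\Pm(\mathcal E')\le1$. If not, $|J(\hat x^k)|\le2A$ for some $k$, and we use \eqref{onestep} with $\Pm(\mathcal E')\le(3A)^{md}\Phi(i+e_k)$. Hence
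\[
\Phi(i)\le t^C\big(e^{md\kappa t}+\max\nolimits_k\Phi(i+e_k)\big).
\]
Since $t^{CR}=e^{o(t)}$, we get $\Phi(0)\le e^{(md\kappa+o(1))t}$. Summing over the systems of chains bounds the probability in the theorem by $e^{-(md-4md\kappa-o(1))t}$, and $\kappa$ is arbitrary.\qed

\section{Hidden independence}\label{sec:hidden}

This section involves two small parameters $\e_0$ and $\eta$, with $1/\e_0$ an integer. They are fixed in Section~\ref{sec:poinc}.

\subsection{Cells and frozen cells}

For some $r_0<\frac14$ there is a $\Z^d$-periodic family of disjoint closed balls of radius $r_0$ such that every unit segment comes within $r_0/4$ of a center. Indeed, take a Poisson process of intensity $r_0^{-d}$ on the torus, and erase each point that has another one within $3r_0$. A given segment misses the $r_0/8$-neighborhood of the remaining points with probability at most $e^{-c/r_0}$, and it suffices to test $r_0^{-C}$ segments. Shrink this family by the factor $\e_0$. We call the resulting balls $Q_z$ \emph{cells}, and the concentric balls $Q_z'$ of half the radius \emph{cores}.

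Let $k=k_0+d$, $E=H_0^k(Q_z')$ and $E_2=H_0^{2k+2d}(Q_z')$. Let $g_z\in E$ be i.i.d.\ up to translation, centered Gaussian, with law $\gamma$ and Cameron--Martin space $H_0^{k+d}(Q_z')$. If their amplitude is small enough, the lower bound in Hypothesis~\ref{hyp} shows that the covariance of $\sum_zg_z$ is dominated by that of $G$. We may thus write
\[
G=G_\circ+\sum\nolimits_zg_z,
\]
with $G_\circ$ an independent Gaussian field, which is $\Z^d$-stationary and mixing.

Fix disjoint open sets $O_j\subset E$ whose union has full measure, and points $\bar g_j\in O_j$ with $\|g-\bar g_j\|_{C^{k_0}}\le\eta$ on $O_j$. Let $\chi_z\in C_c^\infty(Q_z;[0,1])$ equal $1$ on $Q_z'$. All these choices are translates of those for one cell. When $g_z\in O_j$, set $a^-=\exp(G_\circ+\bar g_j-\eta\chi_z)$ on $Q_z$. Then $e^{-2\eta\chi_z}a\le a^-\le a$.

Let $\Lambda_z$ and $\Lambda_z^-$ be the Dirichlet-to-Neumann forms of $a$ and $a^-$ on $Q_z$, and let $K_z=\Lambda_z-\Lambda_z^-\ge0$. Let $\mathcal T$ be the Hilbert space of restrictions of $\dot H_a$ to the complement of the cells, with squared norm
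\[
\Lambda(w)=\int_{\R^d\setminus\bigcup Q_z}a|\nabla w|^2+\sum_z\Lambda_z(w|_{\partial Q_z}).
\]
We identify forms with operators $\mathcal T\to\mathcal T^*$. Clearly $\sum_zK_z\le\Lambda$. If $w^-$ is the $a^-$-harmonic extension of $w$, then $K_z(w)\le\int_{Q_z}(a-a^-)|\nabla w^-|^2$. Since $w\mapsto\nabla w^-(x)$ is uniformly bounded on $\mathcal T$ for $x\in\operatorname{supp}\chi_z$,
\begin{equation}\label{trace}
\tr(\Lambda^{-1}K_z)\le C\big(\e_0,\|G\|_{C^1(Q_z)}\big)\,\eta .
\end{equation}
For the same reason, $g_z\mapsto\Lambda_z(g_z)-\Lambda_z(\bar g_j)$ is $C^1$ with values in the trace class.

\begin{lem}\label{lem:frozen}
There is a random set $\Sc$ of cells such that, for every finite set $A$ of cells,
\begin{gather*}
\Pm(\Sc\cap A=\emptyset\mid G_\circ,g)=p_A:=\det\Big(\mathrm{Id}-\Lambda^{-1}\sum_{z\in A}K_z\Big),\\
\Pm(A\subset\Sc\mid G_\circ,g)\le\prod_{z\in A}\tr(\Lambda^{-1}K_z).
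\end{gather*}
The law $\Pm$ of $\omega=(G_\circ,g,\Sc)$ is $\Z^d$-stationary and ergodic.
\end{lem}

\begin{proof}
Write $\Lambda^{-1}K_z=\sum_iw_{z,i}\otimes w_{z,i}$ in $\mathcal T$. The Gram matrix of the family $(w_{z,i})$ is a positive contraction, hence the kernel of a determinantal process \cite{Ly}. Let $\Sc$ be the set of $z$ such that some $(z,i)$ belongs to this process. The first formula is the usual void probability, and the second follows from Hadamard's inequality.

Fischer's inequality gives $p_{A\cup A'}\le p_Ap_{A'}$ for disjoint $A$ and $A'$. So, for bounded $Z\ge0$, the spatial averages of $Z(G_\circ,g)\mathbf 1_{\Sc\cap A=\emptyset}$ have vanishing conditional variance. Their conditional means converge to a constant. These functions span a dense subspace of $L^2$, which proves ergodicity.
\end{proof}

Cells in $\Sc$ are called \emph{frozen}. A cell is \emph{active} if it is not frozen and $u$ takes no integer value on $\partial Q_z$. By the maximum principle, $u$ then takes none in $Q_z$.

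\subsection{Moves}

\begin{defin}
Let $V=V(G_\circ;g,b)\in E_2$ be measurable, $C^1$ in $(g,b)\in E\times H^{1/2}(\partial Q_z)$, and bounded together with its derivative. Assume that $V$ vanishes for $g$ outside a closed ball contained in one $O_j$, and that
\begin{equation}\label{invis}
\Lambda_z'(g)[V(g,b)]\,b=0\qquad\text{for all }(g,b).
\end{equation}
The associated \emph{move} $T$ in the cell $z$ is defined as follows. If $z$ is active, $T$ replaces $g_z$ by its image under the time-one flow of $V(\cdot,b)$, where $b=u|_{\partial Q_z}$. Otherwise $T\omega=\omega$.
\end{defin}

By \eqref{invis} the Cauchy data on $\partial Q_z$ are constant along the flow. By \eqref{local}, $u$ is then unchanged outside $Q_z$. Hence moves are invertible, they preserve the set of active cells, and moves in different cells commute. Without the frozen set, the Jacobian of a move would involve the whole medium. The next result shows that $\Sc$ cancels this dependence exactly.

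\begin{prop}\label{prop:jac}
We have $T_*\Pm=\varrho\,\Pm$, where $\log\varrho$ is bounded in terms of the bounds on $V$ and depends only on $G_\circ$, $g_z$, $u|_{\partial Q_z}$ and $\mathbf 1_{z\in\Sc}$.
\end{prop}

\begin{proof}
Fix $G_\circ$, the $g_{z'}$ for $z'\ne z$, and a finite set $A\ni z$. Write $g=g_z$ and $b(g)=u|_{\partial Q_z}$. The flow $\Phi_t$ that defines $T$ is also the flow of $\hat V(g)=V(g,b(g))$. We compute the divergence of $\hat V$ for the measure $m=p_A\gamma$.

For $g\in O_j$, the form $\Lambda-\sum_AK_{z'}$ does not depend on $g$. By multiplicativity of determinants,
\[
Dp_A[V]=-p_A\tr(\Lambda^{-1}\Lambda_z'[V]).
\]
Next, $Db[h]$ is the boundary value of $-\Lambda^{-1}\Lambda_z'[h]b$. Differentiating \eqref{invis} in $b$ gives $\Lambda_z'[D_bV\,b']\,b=-\Lambda_z'[V]\,b'$. The embedding $E_2\subset E$ is of trace class, so cyclicity of the trace yields
\[
\tr(D_bV\,Db)=\tr(\Lambda^{-1}\Lambda_z'[V]).
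\]
These two terms cancel. Gaussian integration by parts \cite{Bo} therefore gives, for $Z\in C_b^1(E)$,
\[
\int DZ[\hat V]\,dm=\int Z\,\mathsf d\,dm,\qquad\mathsf d:=\langle V,g\rangle_\gamma-\tr D_gV .
\]
Here $\langle\cdot,\cdot\rangle_\gamma$ is the Cameron--Martin pairing, which is continuous on $E_2\times E$. So $\mathsf d$ is a bounded function of $(G_\circ,g,b)$.

Applying this to $Z\circ\Phi_t$ shows that $m_t=(\Phi_t)_*m$ solves $\dot m_t=(\mathsf d\circ\Phi_{-t})\,m_t$. Thus $m_1=\exp(\int_0^1\mathsf d\circ\Phi_{-t}\,dt)\,m$. This density does not depend on $A$. The events $\{\Sc\cap A=\emptyset\}$ determine the law of $\Sc$ on $\{z\notin\Sc\}$, so the same density is valid there. It remains to restrict to the invariant event that $z$ is active.
\end{proof}

Let $\Pm(d\omega)\nu_\omega(dy)$ be a probability measure, with $\nu_\omega$ unchanged by moves. Let $A(\omega,y)$ and $A'(\omega,y)$ be disjoint sets of cells, both unchanged by moves in the cells of $A\cup A'$. A \emph{move in $A$} is a move in some cell $z$, applied only on the event $\{z\in A\}$. Let $\Ic_A$ be the $\sigma$-algebra of events that are a.s.\ invariant under every move in $A$.

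\begin{cor}\label{cor:ind}
$\Ic_A$ and $\Ic_{A'}$ are conditionally independent given $\Ic_A\cap\Ic_{A'}$.
\end{cor}

\begin{proof}
Let $T$ be a move in $A'$. It commutes with the moves in $A$, so it preserves $\Ic_A$. Its density is $\Ic_A$-measurable by Proposition~\ref{prop:jac}. Hence $\E[Z\circ T\mid\Ic_A]=\E[Z\mid\Ic_A]\circ T$. So $\E[\,\cdot\mid\Ic_A]$ preserves $\Ic_{A'}$-measurability, which is the claim.
\end{proof}

\subsection{The Poincar\'e section}

Let $\Sigma=\{u\in\Z,\ \nabla u\ne0\}$, with the flux measure $\mu$, equal to $|v|$ times the surface measure. Both are unchanged by moves. The flow preserves $\Pm\otimes dx$ modulo $\Z^d$, and $\frac d{dt}u(X_t)=|J|^2(X_t)$, which is a.e.\ positive by Theorem~\ref{th:small}. By Birkhoff's theorem, almost every trajectory therefore crosses each level of $u$ exactly once.

For $y\in\Sigma$, let $\tau(y)$ be the time needed to reach the next integer level, and let $\theta y=X_\tau(y)$. We identify pairs $(\omega,y)$ modulo $\Z^d$ with those for which $y\in[0,1)^d$. Then $\theta$ preserves $\Q:=\bar v_1^{-1}\Pm(d\omega)\mu(dy)$, and for $\Z^d$-stationary $Z$,
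\begin{equation}\label{susp}
\E\int_{[0,1)^d}Z=\bar v_1\,\Q\Big[\int_0^\tau Z(X_t)\,dt\Big],\qquad\int_0^\tau|J|^2(X_t)\,dt=1 .
\end{equation}
Taking $Z=|J|^2$ shows that $\Q$ is a probability measure. We write $\|\cdot\|$ for the norm of $L^2(\Q)$. H\"older's inequality gives $(\int_0^\tau Z)^{12/5}\le\int_0^\tau Z^{12/5}|J|^{-14/5}$ for $Z\ge0$. Since $\frac{14}5<d$, Theorem~\ref{th:small} yields
\begin{equation}\label{tau}
\int_0^\tau(1+|v(X_t)|)\,dt\in L^{12/5}(\Q).
\end{equation}

Let $\Fc^-$ be the $\sigma$-algebra of events invariant under moves in the cells above the level $u(y)$. Define $\Fc^+$ likewise with the cells below that level, and set $\Vc=\Fc^-\cap\Fc^+$. By Corollary~\ref{cor:ind},
\begin{equation}\label{markov}
\Fc^-\text{ and }\Fc^+\text{ are conditionally independent given }\Vc .
\end{equation}
Moves above $u(y)$ do not affect the past trajectory of $y$. So this trajectory is $\Fc^-$-measurable, and $Z\mapsto Z\circ\theta^{-1}$ preserves $\Fc^-$-measurability. The same holds for the future trajectory, $\theta$ and $\Fc^+$. We write $\partial f=f\circ\theta-f$.

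\section{Poincar\'e inequality}\label{sec:poinc}

Let $f\in L^2(\Vc)$, $p\in\R^d$ and $c\in\R$. For $y\in\Sigma$ and $0\le t<\tau(y)$, set
\[
F(X_ty):=f(y)+p\cdot y+ct,\qquad\Xi(X_ty):=\zeta(y):=\partial f+p\cdot(\theta y-y)-c\tau .
\]
Thus $\zeta$ is the jump of $F$ at the next crossing. Set $q=\frac76$. By \eqref{susp} and \eqref{tau}, $F-p\cdot x$ is $\Z^d$-stationary with finite $q$-th moment, and
\begin{equation}\label{Xi}
\E\int_{[0,1)^d}\Xi^2|J|^2=\bar v_1\|\zeta\|^2 .
\end{equation}
The next result says that the variation of $F$ along streamlines controls its variation across them.

\begin{prop}\label{prop:poinc}
For suitable $\e_0$ and $\eta$, and all $(f,p,c)$,
\[
\E\Big[\inf_{\kappa\in\R}\int_{B_d}|F-\kappa|^q\Big]^{1/q}\lesssim\|\zeta\| .
\]
\end{prop}

We need a percolation estimate, which is proved in the appendix. Set
\[
\Zc(x):=\min\Big\{\inf_\ell\max_\ell|\nabla u|,\ \Big(\sup_{B_{5L}(x)}(\Nc+|\nabla u|)\Big)^{-1}\Big\},
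\]
where $\ell$ runs over the paths in $\bar B_L(x)$ from $B_d(x)$ to $\partial B_L(x)$. An \emph{animal} is a finite subset of $\Z^d$ that contains $0$ and is $*$-connected, that is, connected for $\ell^\infty$ adjacency.

\begin{lem}\label{lem:perc}
There are $L>2d$ and $\delta>0$ such that, for every $K$, with probability $1-O(n^{-K})$ every animal with $n$ sites has fewer than $n/4$ sites where $\Zc<\delta$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:poinc}]
We split the proof into four steps.

\step1 Choice of parameters.

Let $\mathcal O(x)=B_{2L}(x)\cap\{|\nabla u|\ge\delta/2\}$. On $\{\Zc(0)\ge\delta\}$, the pairs $(G,\nabla u)$ form a relatively compact set in $C^1(\bar B_{4L})$, and their limits correspond to non-constant solutions. The critical set of a non-constant solution with Lipschitz coefficients has dimension at most $d-2$ \cite{CNV}, so its complement in a ball is connected. By compactness, there is $\delta'>0$ such that on this event $\mathcal O(0)$ lies in a connected subset of $B_{3L-1}\cap\{|\nabla u|\ge2\delta'\}$.

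Take $\e_0$ so small that on this event $\nabla u$ is nearly constant on $B_{10\e_0}(x)$, whenever $x\in\bar B_{3L}$ and $|\nabla u(x)|\ge\delta'$. At most one integer level meets that ball, and the streamline of $x$ stays within $O(\e_0^2)$ of a line there. Follow it in the direction away from that level. By the choice of cells, at a distance between about $2\e_0$ and $3\e_0$ it meets the core of a cell on whose closure $u\notin\Z$.

Call $x\in\Z^d$ \emph{good} if $\Zc(x)\ge\delta$ and every cell meeting $B_{4L}(x)$ is unfrozen and has $g_z\in\mathcal K$. Here $\mathcal K\subset\bigcup_jO_j$ is a compact set with $\gamma(\mathcal K)\ge1-\eta$. Consider $k$ sites at mutual distance more than $10L$. The probability that each has a cell with $g_z\notin\mathcal K$ is at most $(C\eta)^k$. By \eqref{trace} and Lemma~\ref{lem:frozen}, so is the probability that each has $\Zc\ge\delta$ and a frozen cell. There are at most $C^n$ animals of size $n$. For $\eta$ small, these bounds and Lemma~\ref{lem:perc} show that the $*$-component of $0$ in the union of $B_{2d}\cap\Z^d$ and the bad sites has a size with all moments.

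The exterior $*$-boundary $\mathcal W$ of this component consists of good sites and separates $B_d$ from infinity. Like that of any finite $*$-connected set, it is connected \cite{Ti}.

\step2 Local estimate.

We claim that $|c|\lesssim\|\zeta\|$, and that for some $r>0$ and all $x\in B_{3L}$,
\begin{equation}\label{locP}
\E\Big[\mathbf 1_{0\text{ good},\ |\nabla u(x)|\ge\delta'}\inf_\kappa\int_{B_r(x)}|F-\kappa|^2\Big]\lesssim\|\zeta\|^2 .
\end{equation}
On this event, consider the local data: $G_\circ\in C^1(\bar B_{4L})$, the relevant $g_z\in E$, $u\in C^2(\bar B_{4L})$ modulo integers, and the point $x$. They range over a relatively compact set, and the bounds on $\Nc$ pass to its closure. It therefore suffices to prove \eqref{locP} on the sub-event $\mathcal A$ where the data lie in a small neighborhood of a given point of the closure.

For that point, Step~1 provides a cell $z$, active on $\mathcal A$, and a point $x_0\in Q_z'$ on the streamline of $x$. Apply Proposition~\ref{prop:inv} to $G_\circ+g_z$, with $B_{10\rho}(x_0)\subset Q_z'$. Multiply the $V_i$ by a smooth cut-off in $g$ and in $b$ modulo constants. Multiply them also by the indicator of a $C^1$-neighborhood of $G_\circ$ on which $\Nc$ is bounded. For $\beta\in\R^d$ small, $\beta\cdot V$ then generates a move $T_\beta$ that changes $v$ only in $\bar B_{2\rho}(x_0)$.

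Let $\Psi_\beta$ be the map $X_{2t_0}$ of the environment $T_\beta\omega$. By Proposition~\ref{prop:inv}(ii) and the inverse function theorem, there are balls $U^\pm$ around $x^\pm$ and $\beta_0>0$ with the following property. On $\mathcal A$, for $y\in U^-$, the map $\beta\mapsto\Psi_\beta y$ is uniformly Lipschitz on $B_{\beta_0}$, and its image contains $U^+$ and stays close to $x^+$.

The values of $u$ on $\bar B_{2\rho}(x_0)$ lie strictly between those near $x^-$ and those near $x^+$. So the move affects neither the past trajectory of $y$ nor the future trajectory of $\Psi_\beta y$. Now $f$ is invariant under moves, $F$ is determined by $f$ and the past trajectory, and $F+\Xi$ is determined by $f$ and the future trajectory. Hence, for each $\beta$ and almost every $(\omega,y)\in\mathcal A\times U^-$,
\[
(F+\Xi)(\omega,\Psi_\beta y)-F(\omega,y)-2ct_0=\Xi(T_\beta\omega,y).
\]
Square, integrate in $y$ and $\beta$, and take the expectation. By Proposition~\ref{prop:jac}, \eqref{Xi}, and $|J|\gtrsim1$ on $U^-$,
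\[
\E\Big[\mathbf 1_{\mathcal A}\int_{U^+}\int_{U^-}|(F+\Xi)(y')-F(y)-2ct_0|^2\,dy\,dy'\Big]\lesssim\|\zeta\|^2 .
\]
In particular $\E[\mathbf 1_{\mathcal A}\inf_\kappa\int_{U^-}|F-\kappa|^2]\lesssim\|\zeta\|^2$.

Since $\nabla\cdot(Fv)=c$ in $U^-$, this gives $c^2\,\Pm(\mathcal A)\lesssim\|\zeta\|^2$. Some $\mathcal A$ has positive probability, so $|c|\lesssim\|\zeta\|$. Finally, for a fixed $t_1$, the flow $X_{t_1}$ maps a ball $B_r(x)$ into $U^-$ and crosses $\Sigma$ at most once. Thus $|F\circ X_{t_1}-F-ct_1|\le|\Xi|+|\Xi\circ X_{t_1}|$ on that ball, and \eqref{locP} follows.

\step3 Good sites.

Cover the connected set of Step~1 by the balls of \eqref{locP}, centered on a fine grid. This yields constants $\kappa_x$ such that
\[
\Theta(x):=\mathbf 1_{x\text{ good}}\int_{\mathcal O(x)}|F-\kappa_x|^2\quad\text{satisfies}\quad\E\,\Theta(x)\lesssim\|\zeta\|^2 .
\]
If $x$ is good, then $|\nabla u|\ge\delta$ somewhere in $\bar B_L(x)$. So $|\mathcal O(x)\cap\mathcal O(x')|\gtrsim1$ for good neighbors $x$ and $x'$, and $|\kappa_x-\kappa_{x'}|^2\lesssim\Theta(x)+\Theta(x')$.

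Let $\mathcal O=\bigcup_{x\in\mathcal W}\mathcal O(x)$. By Step~1 and (H1), there is a random variable $N\ge1$ with all moments such that $\mathcal W\cup\mathcal O\subset B_N$ and $\operatorname{osc}_{B_d\cup\mathcal O}u\le N$. As $\mathcal W$ is connected, there is a constant $\kappa$ with
\begin{equation}\label{onO}
\int_{\mathcal O}|F-\kappa|^2|J|^2\lesssim N^{2d}\sum_{x\in B_N\cap\Z^d}\Theta(x).
\end{equation}

\step4 Conclusion.

By \eqref{tau} and $|c|\lesssim\|\zeta\|$, we may assume that $c=0$. Let $Y_r$ be the flow of $v/|J|^2$. It preserves $|J|^2dx$ and increases $u$ at unit speed. Almost every trajectory from $B_d$ escapes to infinity, so it runs from $B_d(x)$ to $\partial B_L(x)$ for some $x\in\mathcal W$. By the definition of $\Zc$, it lies in $\mathcal O$ for a set of $r\in[0,N]$ of measure $\gtrsim1$. Hence, on $B_d$,
\[
|F-\kappa|^2\lesssim\int_0^N(\mathbf 1_{\mathcal O}|F-\kappa|^2)\circ Y_r\,dr+N\int_{-1}^N\Xi^2\circ Y_r\,dr .
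\]
Integrate against $|J|^2dx$ on the event $\{N\le n\}$, use \eqref{onO} and \eqref{Xi}, and sum over dyadic $n$. We obtain
\[
\E\Big[N^{-C}\int_{B_d}|F-\kappa|^2|J|^2\Big]\lesssim\|\zeta\|^2 .
\]
Since $\frac{2q}{2-q}=\frac{14}5<d$, H\"older's inequality and Theorem~\ref{th:small} conclude the proof.
\end{proof}

Let $\tilde F$ be the mollification of $F$ at unit scale. Proposition~\ref{prop:poinc} gives
\begin{equation}\label{P}
\E\Big[\int_{[0,1)^d}|F-\tilde F|^q+\sup_{[0,1)^d}|\nabla\tilde F|^q\Big]\lesssim\|\zeta\|^q .
\end{equation}

\section{Proof of the limit theorems}\label{sec:limit}

\subsection{Proof of Theorem~\ref{th:clt}}

Set $\xi:=\theta y-y-\bar v\tau\in L^2(\Q)$ and $S_n\zeta:=\sum_{0\le k<n}\zeta\circ\theta^k$. Call $\zeta\in L^2(\Q)$ an \emph{increment} if $\zeta$ is $\Fc^+$-measurable and $\zeta\circ\theta^{-1}$ is $\Fc^-$-measurable. Examples are $\xi$, $\tau$, and $f$ and $f\circ\theta$ for $f\in L^2(\Vc)$. So are the elements of $\mathcal D$, the closure of $\{\partial f:f\in L^2(\Vc)\}$ in $L^2(\Q)$.

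Let $\zeta$ be an increment. By \eqref{markov}, the $\zeta\circ\theta^k$ are martingale differences if $\Q[\zeta\mid\Vc]=0$. They are martingale differences in reversed order if $\Q[\zeta\circ\theta^{-1}\mid\Vc]=0$. In Steps 1--4, the function $F$ corresponds to $p=0$ and $c=0$, and we argue on each component of $\xi$.

\step1 Ergodicity.

If $f\in L^2(\Vc)$ and $\partial f=0$, then $F$ is constant in space by Proposition~\ref{prop:poinc}. So $f$ is deterministic by Lemma~\ref{lem:frozen}. The forward and backward Birkhoff limits of an increment coincide. They are thus $\Vc$-measurable and invariant, hence deterministic. By truncation, the same holds for products of two increments. In particular, the martingale invariance principle \cite{HH} applies to both kinds of martingale differences above, with deterministic covariance.

\step2 Tightness.

We have $\xi=\int_0^\tau(\nabla\cdot\sigma_1)(X_t)\,dt$. By \eqref{susp}, an integration by parts, (H1) and \eqref{P},
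\[
\bar v_1|\Q[f\xi]|=\Big|\E\int_{[0,1)^d}\big((F-\tilde F)(v-\bar v)-\sigma_1\nabla\tilde F\big)\Big|\lesssim\|\partial f\| .
\]
So there is $\zeta_0\in\mathcal D$ with
\begin{equation}\label{H-1}
\Q[f\xi]=\Q[\zeta_0\,\partial f]\qquad\text{for all }f\in L^2(\Vc).
\end{equation}
Equivalently, $f_0:=\Q[\xi+\zeta_0\mid\Vc]=\Q[\zeta_0\circ\theta^{-1}\mid\Vc]$. Then
\[
\xi=(\xi+\zeta_0-f_0)-(\zeta_0\circ\theta^{-1}-f_0)+(\zeta_0\circ\theta^{-1}-\zeta_0)
\]
is the sum of a martingale difference, a reversed martingale difference and a coboundary. Hence $\|S_n\xi\|\lesssim\sqrt n$, and the processes $S_{\lfloor nt\rfloor}\xi/\sqrt n$ are tight, with continuous limits.

\step3 Sublinearity.

We claim that, for $\zeta\in\mathcal D$,
\begin{equation}\label{sub}
\inf_{b}\,\Q\big[1\wedge|n^{-1/2}S_n\zeta-b|\big]\to0,
\end{equation}
where $b$ runs over the $\Fc^-$-measurable variables. The same holds in reversed time with $\Fc^+$.

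Let $Y_n\in\R^d$ be the $n$-th crossing point, starting from $Y_0\in[0,1)^d$. Let $z_n\in\Z^d$ be closest to $n\bar v/\bar v_1$. Since $u(Y_n)-u(Y_0)=n$, the variables $Y_n\cdot e_1-n$ are tight. With Step~2, this shows that $(Y_n-z_n)/\sqrt n$ is tight.

For $f\in L^2(\Vc)$, let $\hat f(z)$ be the average of $f$ for the measure $e^{-|y-z|}\mu(dy)$. It is invariant under all moves. Write
\[
f(Y_n)-\hat f(z_n)=(f-\tilde F)(Y_n)+\big(\tilde F(Y_n)-\tilde F(z_n)\big)+(\tilde F-\hat f)(z_n).
\]
We check that each term, divided by $\sqrt n$, is tight uniformly in $n$ and in $f$ with $\|\partial f\|\le1$.

For the first term, \eqref{susp} gives $|f-\tilde F|(y)\le\int_0^\tau(|F-\tilde F||J|^2+|v||\nabla\tilde F|)\,dt$, which is bounded in $L^1(\Q)$ by \eqref{P}. The third term is handled by the same bound, the bound on $\nabla\tilde F$, and stationarity, because the $\omega$-marginal of $\Q$ is absolutely continuous with respect to $\Pm$. The second term is at most $C|Y_n-z_n|(\mathsf M(Y_n)+\mathsf M(z_n))$, where $\mathsf M$ is the maximal function of $\nabla\tilde F$. By \eqref{P} and the maximal ergodic theorem, $\sup_{[0,1)^d}\mathsf M$ is bounded in $L^q(\Pm)$. Under $\Q$, the variable $\mathsf M(Y_n)$ has the law of $\mathsf M(Y_0)$. This proves tightness.

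Consequently, for $\zeta=\partial f$, the left side of \eqref{sub} tends to zero with $\|\zeta\|$, uniformly in $n$. By continuity this extends to $\mathcal D$. Since \eqref{sub} is obvious for each fixed $\partial f$, it holds on $\mathcal D$.

If also $\|S_n\zeta\|\lesssim\sqrt n$, then uniform integrability turns \eqref{sub} into
\begin{equation}\label{sub2}
n^{-1/2}\big(S_n\zeta-\Q[S_n\zeta\mid\Fc^-]\big)\to0\quad\text{in }L^1 .
\end{equation}
In reversed time, together with the martingale central limit theorem, this yields a Liouville property:
\begin{equation}\label{liou}
\zeta\in\mathcal D\quad\text{and}\quad\Q[\zeta\circ\theta^{-1}\mid\Vc]=0\qquad\Longrightarrow\qquad\zeta=0 .
\end{equation}

\step4 Martingale approximation.

On $L^2(\Vc)$ let $Pf=\Q[f\circ\theta\mid\Vc]$. Then $P^*f=\Q[f\circ\theta^{-1}\mid\Vc]$ and $\Q[f(1-P)f]=\frac12\|\partial f\|^2$. Set $\bar\xi=\Q[\xi\mid\Vc]$, and for $\lambda>0$ solve
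\[
(\lambda+1-P)f_\lambda=\bar\xi,\qquad(\lambda+1-P^*)g_\lambda=\lambda f_\lambda .
\]
By \eqref{H-1}, $\lambda\|f_\lambda\|^2+\|\partial f_\lambda\|^2\lesssim1$. Also $\|g_\lambda\|\le\|f_\lambda\|$, so $\|\partial g_\lambda\|\lesssim1$, and as $\lambda\downarrow0$,
\[
\Q[\partial g_\lambda\circ\theta^{-1}\mid\Vc]=\lambda(f_\lambda-g_\lambda)\to0 .
\]
By \eqref{liou}, $\partial g_\lambda\rightharpoonup0$. Therefore
\[
\lambda\|f_\lambda\|^2=\Q[g_\lambda\bar\xi]=\Q[\zeta_0\,\partial g_\lambda]\to0 .
\]

Let $\zeta\in\mathcal D$ be a weak limit point of $\partial f_\lambda$. Then $\Q[\zeta\mid\Vc]=-\bar\xi$, so $M:=\xi+\zeta$ is a martingale difference. By Step~2, $\|S_n\zeta\|\lesssim\sqrt n$. Moreover
\[
\|\Q[S_n\zeta\mid\Fc^-]\|=\Big\|\sum_{k<n}P^k\bar\xi\Big\|\le3\|f_{1/n}\|=o(\sqrt n).
\]
By \eqref{sub2}, $S_n\zeta/\sqrt n\to0$ in probability. With the tightness of Step~2, we get
\begin{equation}\label{approx}
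n^{-1/2}\max_{k\le n}|S_k\xi-S_kM|\to0\quad\text{in probability.}
\end{equation}

\step5 Non-degeneracy and conclusion.

Take $p\in\R^d$ and $c=p\cdot\bar v$ in Section~\ref{sec:poinc}, so that the jump is $\partial f+p\cdot\xi$. Since $F-p\cdot x$ is stationary and integrable, \eqref{P} gives
\[
|p|=\Big|\E\int_{[0,1)^d}\nabla\tilde F\Big|\lesssim\|\partial f+p\cdot\xi\| .
\]
By density, $|p|\lesssim\|p\cdot M\|$. Hence $D:=\frac12\bar v_1\Q[M\otimes M]$ is positive definite.

By stationarity of $G$, we may start the tracer uniformly in $[0,1)^d$. Its last crossing then has law $\bar v_1\tau\,\Q$. The martingale invariance principle holds stably, hence also under this absolutely continuous law, and so does \eqref{approx}. By Step~1, $S_n\tau/n\to1/\bar v_1$. By \eqref{tau}, the fluctuations within the first $n$ steps are uniformly $o(\sqrt n)$. A time change concludes the proof.\qed

\subsection{Proof of Theorem~\ref{th:plume}}

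By density we may take $c_0,\varphi\in C_c(\R^d)$. The integral in the statement equals $\int c_0(x)\varphi(\e X_{t/\e^2}(x/\e)-\bar vt/\e)\,dx$. Its mean converges by Theorem~\ref{th:clt}. For the second moment, start two tracers uniformly in the lattice cubes that contain $x/\e$ and $x'/\e$, where $x-x'\notin\R\bar v$. It suffices to show that their Brownian limits are independent.

Let $Y_k$ and $Y_k'$ be their crossings of the level $k$, and let $M_k$ and $M_k'$ be the values of $M$ there. Condition on the event that both initial segments between integer levels have duration at most $K$ and that $|\phi_1|\le K$ at both starting points. Its probability tends to $1$ as $K\uparrow\infty$, uniformly in $\e$. The laws of $(\omega,Y_k)$ and $(\omega,Y_k')$ modulo $\Z^d$ are then bounded by $C_K\Q$. We may discard the first $O(1/\e)$ levels, so that $k$ lies above both initial segments.

Let $\Ic_k$ be the $\sigma$-algebra of events invariant under moves above the level $k$. Then $Y_k$ is $\Ic_k$-measurable and $M_k$ is $\Ic_{k+1}$-measurable. If $Z$ is bounded and $\Ic_k$-measurable, the law of $(\omega,Y_k)$ weighted by $Z$ has an $\Fc^-$-measurable density with respect to $\Q$. Indeed, this density is obtained by integrating $Z$ over the second starting point and along the past trajectory of the first tracer. Hence $M_k$ and $M_k'$ are martingale differences for $(\Ic_k)$. For the same reason, their conditional covariances are the values of $\Q[M\otimes M\mid\Vc]$ at $Y_k$ and $Y_k'$. These average to $\Q[M\otimes M]$ by Step~1 above. Lindeberg's condition follows from the domination by $\Q$.

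Let $R=\e^{-1/2}$, and let $k_*$ be the first $k$ with $|Y_k-Y_k'|\le3R$. Let $M^R$ be $M$ times the indicator that the segment from $y$ to $\theta y$ stays in $B_R(y)$. It is invariant under moves in the cells that do not meet $B_R(y)$, because this is true with $\xi+\partial f$ in place of $M$. Apply Corollary~\ref{cor:ind} to the cells above the level $k$ that meet $B_R(Y_k)$, and to the other cells above that level. On $\{k<k_*\}$, the variables $M_k^R$ and $M_k'^R$ are then independent given $\Ic_k$. Therefore
\[
\E\big[\mathbf 1_{k<k_*}\big|\E[M_k\otimes M_k'\mid\Ic_k]\big|\big]\lesssim_K\|M-M^R\|\to0 .
\]

Continue the two martingales after $k_*$ with independent Gaussian increments of covariance $\Q[M\otimes M]$. They then converge to independent Brownian motions. The projection on $\bar v^\perp$ of the difference of the limiting positions is a non-degenerate Brownian motion in dimension $d-1\ge2$, started away from $0$. It never hits $0$. With \eqref{approx}, this gives $\Pm(k_*\le T\e^{-2})\to0$ for every $T$. The continuation is thus irrelevant, and the two limits are independent.\qed

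\appendix

\section{Gaussian and percolation estimates}

\subsection{Proof of Lemma~\ref{lem:N}}

For a symmetric matrix $A$, we have up to a constant factor
\[
\E[(A:H_\lambda)^2]=\int|\hat\psi(k)|^2(k\cdot Ak)^2\lambda^{d+2\nu}\hat{\mathcal C}(\lambda k)\,dk\simeq|A|^2 .
\]
The spectral density of $H_\lambda$ has mass $O(1)$ and is bounded by $C\lambda^{-d}$. By Wick's formula, the same holds for $H_\lambda\otimes H_\lambda-\mathsf T_\lambda$. Since $d\ge3$, the $H^{-1}(B_2)$ norm of this field has second moment $O(\lambda^{-2})$. By hypercontractivity,
\begin{equation}\label{chaos}
\E\big[\|H_\lambda\otimes H_\lambda-\mathsf T_\lambda\|_{H^{-1}(B_2)}^p\big]^{1/p}\lesssim p/\lambda .
\end{equation}
As $\|G\|_{C^s(B_3)}$ has Gaussian tails, summing over $\lambda$ gives the tail bound. The last claim follows from $|H_\lambda|\lesssim\Nc(x)\lambda^{1/4}$ and $|\lambda^{\nu-2}P_\lambda\nabla^2g|\lesssim\lambda^{-2}\|g\|$ on $B(x)$.\qed

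\subsection{Proof of Lemma~\ref{lem:perc}}

Let $m=64d(d+1)$ and $L=d+4m$.

\step1 We have $\Pm(\Zc(0)<\delta)\lesssim\delta^{m/2}$.

Fix a small $\epsilon>0$. Outside an event of probability $O(\delta^K)$ for every $K$, the quantities $\Nc+|\nabla u|$, $\sqrt a$ and $|\nabla J|$ are at most $\delta^{-\epsilon}$ on $B_{5L}$. Then $\Zc(0)<\delta$ requires a path on which $|\nabla u|<\delta$. This path crosses $m$ fixed annuli of unit width, at mutual distance at least $1$. In each of them the set $\{|J|\le2\delta^{1-\epsilon}\}$ has volume $\gtrsim\delta^{d-1}$. By Markov's inequality and Theorem~\ref{th:small}, this has probability $\lesssim\delta^{m(\alpha(1-\epsilon)-d+1)}$. Take $\alpha$ close to $d$.

\step2 Localization.

Write $G=\mathcal C_0*W$, with $W$ a white noise and $\hat{\mathcal C}_0$ proportional to $\hat{\mathcal C}^{1/2}$. Let $\Zc_R(x)$ be the conditional expectation of $\Zc(x)$ given $W$ on $B_R(x)$. We claim that $\|\Zc-\Zc_R\|_{L^p(\Pm)}\lesssim_pR^{-1/2}$ for all $p$.

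Resample $W$ outside $B_R$, and denote the new objects by primes. All bounds below hold in every $L^p(\Pm)$. By Hypothesis~\ref{hyp}, $|x|^K\mathcal C_0\in L^2$ for all $K$. Interpolating with $C^{s'}$, where $s<s'<\nu$, gives $\|G-G'\|_{C^s(B_{R/2})}=O(R^{-K})$. Using \eqref{chaos} for $\lambda\ge R$, we deduce $\sup_{B_{5L}}|\Nc-\Nc'|=O(R^{-1/2})$.

Let $w\in\Hc(B_{R/2})$ have the same trace as $u'$. The energy estimate gives $\|w-u'\|_{H^1}=O(R^{-K})$. Since $u-u'=\phi_1-\phi_1'$, Caccioppoli's inequality, (H1) and (H2) give $\|\nabla(u-w)\|_{L^2(B_{6L})}=O(R^{-1})$. By Schauder estimates, $\sup_{B_{5L}}|\nabla u-\nabla u'|=O(R^{-1})$. The claim follows, because $\Zc$ is Lipschitz in $(\Nc,\nabla u)$ for the uniform norm.

\step3 Counting.

We coarse-grain as for greedy lattice animals \cite{Ma}. Let $R_0$ be large and dyadic, and set $\delta=R_0^{-1/16}$. For dyadic $R\ge R_0$, let $A_R(x)=\{|\Zc_{2R}-\Zc_R|(x)>R^{-1/8}\}$. Enlarge $A_{R_0}(x)$ by the event $\{\Zc_{R_0}(x)<2\delta\}$. Then $\{\Zc(x)<\delta\}\subset\bigcup_RA_R(x)$. The events $A_R(x)$ have range of dependence $4R$. By Steps 1 and 2, their probability is at most $\ell^{-d}$, where $\ell=R^{d+1}$. It is also $O(R^{-K})$ for every $K$ as $R\uparrow\infty$.

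Suppose that $\ell\le\sqrt n$. An animal of size $n$ is covered by a $*$-connected union of at most $Cn/\ell$ lattice cubes of side $\ell$, and there are at most $e^{Cn/\ell}$ such unions. Let $Z$ be the number of sites of a given union at which $A_R$ occurs. H\"older's inequality over $(5R)^d$ sublattices gives $\E\exp(Z/(5R)^d)\le e^{Cn/\ell}$. Hence, outside an event of probability $e^{-\sqrt n}$, every animal of size $n$ has at most $CR^dn/\ell=Cn/R$ such sites.

For the remaining $R$, a union bound shows that with probability $1-O(n^{-K})$ no $A_R(x)$ occurs with $|x|_\infty\le n$. Finally, $\sum_{R\ge R_0}Cn/R<n/4$ for $R_0$ large.\qed

\end{document}
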